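\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ntr}{ntr}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\title{The Dynamic Programming Formulation of Knapsack\\ is Essentially Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

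\begin{abstract}
The knapsack polytope with $n$ items and capacity $W$ has a linear programming formulation of size $O(nW)$, which comes from Bellman's dynamic program. The known lower bounds are stated in terms of $n$. In terms of the capacity they give at best $W^c$ for a constant $c$ bounded away from~$1$, which leaves room for formulations of size $\mathrm{poly}(n)\,W^{1-\eps}$.

We prove unconditionally that such formulations do not exist, even among semidefinite programs:
\begin{center}
For every $\eps>0$ and all large $W$, some knapsack polytope with capacity at most $W$\\
and at most $W^\eps$ items has no semidefinite formulation of size less than $W^{1-\eps}$.
\end{center}
We also obtain \textbf{(1)} the tight exponent $d$ for knapsack with $d$ constraints, \textbf{(2)} the same bounds for subset sum and unbounded knapsack, \textbf{(3)} the explicit bound $W/2^{O(\log^{2/3}W)}$ for linear programs, and \textbf{(4)} a lower bound of $(1/\delta)^{1-o(1)}$ for relaxations with integrality gap $1+\delta$.
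\end{abstract}

\section{Introduction}

In the \textsc{Knapsack} problem we are given $n$ items with integer weights, a profit for each item, and a capacity $W$. The task is to find a most profitable set of items of total weight at most $W$. For fixed weights, this means maximizing a linear function over the \emph{knapsack polytope}, the convex hull of the feasible $0/1$ vectors.

Knapsack constraints occur in many integer programs, so one would like to describe this polytope by a small linear or semidefinite program, using auxiliary variables if needed. The textbook description comes from Bellman's dynamic program~\cite{Bel57}. Feasible sets correspond to paths in an acyclic network with $O(nW)$ arcs, and the knapsack polytope is a projection of the flow polytope of this network~\cite{MRC90,CCZ10}.

Possible improvements have been studied from several directions:
\begin{itemize}
\item There is no formulation of size polynomial in $n$. Pokutta and Van Vyve~\cite{PV13} proved a lower bound of $2^{\Omega(\sqrt n)}$ for linear programs; see also Avis and Tiwary~\cite{AT15}. A recent preprint~\cite{BI26} improves this to $2^{\Omega(n)}$.
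\item For every fixed $\delta>0$, Bienstock~\cite{Bie08} gave a relaxation of polynomial size with integrality gap $1+\delta$, partly answering a question of Van Vyve and Wolsey~\cite{VW06}.
\item For algorithms, Abboud, Bringmann, Hermelin and Shabtay~\cite{ABHS22} ruled out running time $\mathrm{poly}(n)\,W^{1-\eps}$ under the Strong Exponential Time Hypothesis (SETH). Bringmann and Slusallek~\cite{BS21} did so under the Hyperclique hypothesis. Both hypotheses were refuted in 2026; see~\cite{CIMY26,Fis26}.
\end{itemize}
None of these results determines how the size of a formulation must depend on the capacity. This is the question we study:
\begin{center}
\emph{Does every knapsack polytope have a linear or semidefinite formulation\\
of size $\mathrm{poly}(n)\,W^{1-\eps}$, for some constant $\eps>0$?}
\end{center}
We show that the answer is no. We construct knapsack polytopes with $W^{o(1)}$ items all of whose semidefinite formulations have size $W^{1-o(1)}$. On these instances, the dynamic programming formulation is optimal up to a factor $W^{o(1)}$. The result extends to any fixed number of constraints, to subset sum and unbounded knapsack, and to approximate formulations.

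Our bounds concern the size of formulations and say nothing about running time. They settle the exponent of $W$. They do not decide whether the full product $nW$ is necessary when $n$ is a large power of $W$.

\subsection{Related Work}

Lower bounds on formulations rest on Yannakakis' connection to matrix factorizations~\cite{Yan91}, which was extended to semidefinite programs in~\cite{FMPTW15,GPT13} and to approximate formulations in~\cite{BFPS15}. The first superpolynomial bounds for general semidefinite formulations of explicit polytopes are due to Lee, Raghavendra and Steurer~\cite{LRS15}. They convert a lower bound against degree-$t$ sums of squares into a size bound of the form $(D/\log D)^{t/4}$, where the degree-$t$ relaxation itself has size about $D^{t/2}$. Exponential semidefinite lower bounds were obtained in 2026~\cite{BI26,KL26}.

The closest result to ours is the $2^{\Omega(n)}$ bound for knapsack in~\cite[Appendix~B.5]{BI26}. Its instances have capacity $2^{O(n)}$, so it gives $W^c$ for some constant $c>0$. It reduces from the stable set polytope and spends a base-four digit on every vertex and edge of the graph, so this route cannot give an exponent above $1/2$.

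Our weights are adapted from the conditional lower bounds for \textsc{Subset Sum}. Checking that many copies of a variable agree with a single digit is the main idea of~\cite{ABHS22}. It builds on Behrend's construction~\cite{Beh46} and on~\cite{ALW14}. The layout with one group of items for every small set of variables, together with a counter and a checklist, follows~\cite{BS21}. For $d$ constraints, the analogue of our bound under SETH is~\cite[Corollary~C.3]{BDW26}.

\subsection{Formulations and Their Size}

An \emph{instance} with $d$ constraints consists of weight vectors $w_1,\dots,w_d\in\Z_{>0}^n$ and capacities $b_1,\dots,b_d\in\Z_{>0}$. A vector $\xi\in\Z_{\ge0}^n$ is \emph{feasible} if $w_i\cdot\xi\le b_i$ for all $i$. It is \emph{tight} if all these inequalities hold with equality. The knapsack, subset sum and unbounded knapsack polytopes are
\[
K=\conv\{\xi\in\{0,1\}^n \text{ feasible}\},\quad
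K^{=}=\conv\{\xi\in\{0,1\}^n \text{ tight}\},\quad
K^{\infty}=\conv\{\xi\in\Z_{\ge0}^n \text{ feasible}\}.
\]

A \emph{linear formulation of size $r$} of a convex set $R$ expresses $R$ as $\pi(\R_{\ge0}^r\cap L)$, where $L$ is an affine subspace and $\pi$ is an affine map. A \emph{semidefinite formulation of size $r$} uses the cone $\mathbb S_+^r$ of positive semidefinite $r\times r$ matrices in place of $\R_{\ge0}^r$. Linear formulations are the diagonal special case. The coefficients are arbitrary real numbers, and a formulation need not be symmetric or efficiently constructible.

A convex set $R\supseteq K$ is a \emph{$(1+\delta)$-relaxation} of $K$ if $\sup_{\xi\in R}p\cdot\xi\le(1+\delta)\max_{\xi\in K}p\cdot\xi$ for every profit vector $p\ge0$.

\subsection{Our Results}

\paragraph{Semidefinite Formulations.}
Our main theorem covers every fixed number of constraints. The case $d=1$ answers the question above.

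\begin{theorem}\label{thm:sdp}
Let $d\ge1$ be an integer and let $\eps\in(0,1)$. For every sufficiently large $W$ there is an instance with $d$ constraints, at most $W^\eps$ items and capacities at most $W$ for which the following statements hold.
\begin{enumerate}
\item Every semidefinite formulation of $K$, $K^=$ or $K^\infty$ has size at least $W^{d-\eps}$.
\item Every semidefinite formulation of a $(1+W^{-1-\eps})$-relaxation of $K$ has size at least $W^{d-\eps}$.
\end{enumerate}
\end{theorem}

The exponent $d$ is best possible, because dynamic programming attains it. This upper bound is well known.

\begin{proposition}\label{prop:upper}
For every instance with $d$ constraints, $n$ items and capacities at most $W$, the polytopes $K$, $K^=$ and $K^\infty$ have linear formulations of size $O(n(W+1)^d)$.
\end{proposition}

\paragraph{Linear Formulations.}
For linear programs we have a shorter proof with an explicit error term.

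\begin{theorem}\label{thm:lp}
Fix $d\ge1$. For every sufficiently large $W$ there is an instance with $d$ constraints, $2^{O(\log^{2/3}W)}$ items and capacities at most $W$ such that every linear formulation of $K$, $K^=$ or $K^\infty$ has size at least $W^d/2^{O(\log^{2/3}W)}$.
\end{theorem}

On these instances, the lower and upper bounds differ by a factor $2^{O(\log^{2/3}W)}$.

\paragraph{Approximate Formulations.}
Part~2 of Theorem~\ref{thm:sdp} rules out a polyhedral or semidefinite approximation scheme of size $\mathrm{poly}(n)\,(1/\delta)^{1-\eps}$.

\begin{corollary}\label{cor:apx}
Let $\eps\in(0,1)$. For every sufficiently small $\delta>0$ there is an instance with one constraint and at most $(1/\delta)^\eps$ items such that every semidefinite formulation of a $(1+\delta)$-relaxation of $K$ has size at least $(1/\delta)^{1-\eps}$.
\end{corollary}

\paragraph{Structure of the Paper.}
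Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:sdp}, and Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:hardness} contains the full proofs of all lower bounds. Section~\ref{sec:upper} recalls the upper bound, and Section~\ref{sec:open} lists open problems.

\section{Technical Overview of Our Main Result}\label{sec:overview}

Consider one constraint. We work with $k$ variables $x_1,\dots,x_k$ over a domain of size $D$, where $k$ is a constant and $D$ grows. The aim is an instance with capacity $O(D^k)$ that needs formulations of size almost $D^k$. No step may lose a constant factor in the exponent.

\begin{description}
\item[Construction of the instance.]
Fix an arity $a$ much smaller than $k$. For every set $Q$ of $a$ variables there is a group of $D^a$ items, one for each assignment to $Q$. A tight solution picks one item from every group, and thus proposes many values for each variable. One digit of the weights forces the \emph{average} of these values to equal a reference value. The profits then penalize their variance. So each variable costs only a factor $O(D)$ in the capacity, and the polytope can express any sum of functions of $a$ variables.

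\item[Construction of the profits.]
Any two sets $Q,Q'$ share a bit, which is looked up in a table indexed by the values of the variables in $Q\cap Q'$. Each $Q$ imposes a parity constraint on its bits, and together these constraints are contradictory. Hence for every choice of tables, the statement that some constraint is violated gives a valid inequality.

\item[Hardness for sums of squares.]
Call a set of bits \emph{light} if it ignores an $\eps$-fraction of the variables. Squares of combinations of light monomials cannot prove the inequality. The reason is that the bits crossing a balanced cut of the constraints cannot be covered by two light sets. It matters here that a bit can depend on several variables. Otherwise every set of bits would split into two sets that each involve only half of the variables, and the argument would stop at $D^{k/2}$.

\item[Hardness for all semidefinite programs.]
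As in~\cite{LRS15}, we turn a formulation of size $r$ into the square of a matrix polynomial of degree $O(\log D)$ in the table entries. On a random assignment $x$, a monomial of this degree reads a non-light set of bits with probability roughly $D^{-(1-\eps)k}$ at most. We normalize the factorization so that this probability is multiplied by only $O(r)$. Thus $r$ must be roughly $D^{(1-\eps)k}$ or more.
\end{description}

\section{Preliminaries}\label{sec:prelim}

\subsection{General Notation}

We write $[k]=\{1,\dots,k\}$. For a tuple $x$ and a set $Q$ of indices, $x_Q$ is the restriction of $x$ to $Q$. Expectations are over uniform distributions. For an $r\times r$ matrix $M$ we write $\ntr M=\tr(M)/r$ for the normalized trace and $\|M\|_F$ for the Frobenius norm. The relation $M\preceq M'$ means that $M'-M$ is positive semidefinite.

For $z\in\{\pm1\}^E$ and $F\subseteq E$, let $\chi_F(z)=\prod_{e\in F}z_e$. These characters form an orthonormal basis, and $\chi_F\chi_{F'}=\chi_{F\triangle F'}$.

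\subsection{Formulations and Factorizations}

The \emph{psd rank} of a matrix $S$ is the least $r$ such that $S(y,x)=\tr(A_yB_x)$ for some $A_y,B_x\in\mathbb S_+^r$. The \emph{nonnegative rank} is the least such $r$ when all factors must be diagonal. We use one direction of the factorization theorem.

\begin{lemma}[\cite{Yan91,FMPTW15,GPT13,BFPS15}]\label{lem:factor}
Let $R$ have a semidefinite formulation of size $r$. Let $\xi^x$ be points of $R$, and let $f_y$ be affine functions that are nonnegative on $R$. Then the matrix $S(y,x)=f_y(\xi^x)$ has psd rank at most $r+1$. If the formulation is linear, then $S$ has nonnegative rank at most $r+1$.
\end{lemma}

\begin{proof}
Write $R=\pi(\mathbb S_+^r\cap L)$. By passing to the smallest face of $\mathbb S_+^r$ that contains $\mathbb S_+^r\cap L$, we may assume that $L$ contains a positive definite matrix. Strong duality then gives $A_y\succeq0$ and $\alpha_y\ge0$ with $f_y(\pi(Z))=\tr(A_yZ)+\alpha_y$ for all $Z\in L$. Choose $Z_x\in\mathbb S_+^r\cap L$ with $\pi(Z_x)=\xi^x$, and use the factors $A_y\oplus\alpha_y$ and $Z_x\oplus1$. The linear case follows in the same way from linear programming duality.
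\end{proof}

The next lemma is needed only for Theorem~\ref{thm:lp}.

\begin{lemma}[Kaibel and Weltge {\cite[proof of Theorem~1]{KW15}}]\label{lem:kw}
Let $\mathcal A$ and $\mathcal B$ be families of subsets of a set of size $t$, such that $|y\cap x|\ne1$ for all $y\in\mathcal A$ and $x\in\mathcal B$. Then at most $2^t$ pairs in $\mathcal A\times\mathcal B$ are disjoint.
\end{lemma}

\section{Hardness Results}\label{sec:hardness}

Throughout this section, $k>a\ge2$ and $D\ge2$ are integers. We put
\[
\DD=\{0,\dots,D-1\},\qquad \cQ=\binom{[k]}{a},\qquad m=|\cQ|,\qquad \lambda=\binom{k-1}{a-1},\qquad N=m+k.
\]
Each $v\in[k]$ lies in exactly $\lambda$ members of $\cQ$.

\subsection{Table Knapsacks}

All our lower bounds use the following instances.

\begin{definition}[Table Knapsack]
Let $d$ divide $k$ and let $\kappa=k/d$. The \emph{Table Knapsack} with parameters $(d,k,a,D)$ has $N$ groups of items:
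\begin{itemize}
\item for each $Q\in\cQ$, a group of \emph{tuple items} $(Q,u)$ with $u\in\DD^Q$;
\item for each $v\in[k]$, a group of \emph{reference items} $(v,t)$ with $t\in\DD$.
\end{itemize}
Number the groups $0,\dots,N-1$, and let $g(I)$ be the number of the group of item $I$. For $v\in[k]$, let $e_v(Q,u)=u_v$ if $v\in Q$, let $e_v(v,t)=\lambda(D-1-t)$, and let $e_v(I)=0$ for all other items. Put $h=N\lambda D$ and $H=N2^Nh^\kappa$. For $i\in[d]$, the weights and the capacity are
\begin{align*}
w_i(I)&=H+2^{g(I)}h^\kappa+\sum_{j=1}^{\kappa}e_{(i-1)\kappa+j}(I)\,h^{j-1},\\
b_i&=NH+(2^N-1)h^\kappa+\sum_{j=1}^{\kappa}\lambda(D-1)\,h^{j-1}.
\end{align*}
For $x\in\DD^k$, let $\xi^x$ be the $0/1$ vector that selects all items $(Q,x_Q)$ and all items $(v,x_v)$.
\end{definition}

The number of items and the capacities satisfy
\begin{equation}\label{eq:size}
n\le ND^a\qquad\text{and}\qquad b_i<(N+1)H=C_0D^{k/d},\quad\text{where } C_0=(N+1)N2^N(N\lambda)^{k/d}.
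\end{equation}

\begin{proposition}\label{prop:tight}
A feasible vector selects at most $N$ items, counted with multiplicity. A vector in $\Z_{\ge0}^n$ is tight if and only if it selects exactly one item from each group, say $(Q,u^Q)$ and $(v,t_v)$, and
\begin{equation}\label{eq:average}
\sum_{Q\ni v}u^Q_v=\lambda t_v\qquad\text{for all } v\in[k].
\end{equation}
In particular, every $\xi^x$ is tight.
\end{proposition}

\begin{proof}
The first claim holds because every weight exceeds $H$ and $b_i<(N+1)H$. For a selection of at most $N$ items we have $\sum_I e_v(I)\le N\lambda(D-1)<h$ and $\sum_I2^{g(I)}<N2^N$, so adding the weights causes no carries. Hence the selection is tight if and only if it has exactly $N$ items, $\sum_I2^{g(I)}=2^N-1$, and $\sum_Ie_v(I)=\lambda(D-1)$ for all $v$.

If $N$ powers of two sum to $2^N-1$, they are distinct. Otherwise, merging equal terms would write $2^N-1$ as a sum of fewer than $N$ distinct powers of two. So each group is used exactly once, and the equations for $e_v$ become~\eqref{eq:average}.
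\end{proof}

A \emph{table system} is a family $c$ of functions $c_Q\colon\DD^Q\to[-5,5]$, one for each $Q\in\cQ$. Its value at $x\in\DD^k$ is $c(x)=\sum_Qc_Q(x_Q)$. We call it \emph{nonnegative} if $c(x)\ge0$ for all $x$.

\begin{lemma}[The Encoding Lemma]\label{lem:encoding}
Let $\beta=10N^3D^2\sum_{i=1}^d b_i$. For every nonnegative table system $c$ there is a profit vector $p\ge0$ such that
\begin{enumerate}
\item[(a)] $p\cdot\xi\le\beta$ for every feasible $\xi\in\Z_{\ge0}^n$, and
\item[(b)] $\beta-p\cdot\xi^x=c(x)$ for every $x\in\DD^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a cost for each item by
\[
q(Q,u)=c_Q(u)+5m\sum_{v\in Q}u_v^2,\qquad q(v,t)=-5m\lambda t^2 .
\]
Since $a,\lambda,m\le N$, we have $|q(I)|\le10N^2D^2$. Let $p(I)=10N^3D^2\sum_iw_i(I)-q(I)$. Then $p\ge0$ and
\begin{equation}\label{eq:slack}
\beta-p\cdot\xi=10N^3D^2\sum_{i=1}^d(b_i-w_i\cdot\xi)+q\cdot\xi .
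\end{equation}

Suppose that $\xi$ is feasible but not tight. The first term of~\eqref{eq:slack} is then at least $10N^3D^2$. As $\xi$ selects at most $N$ items, $q\cdot\xi\ge-10N^3D^2$, and (a) follows.

Now let $\xi$ be tight, so that the first term vanishes. By~\eqref{eq:average} we have $\sum_{Q\ni v}(u_v^Q)^2-\lambda t_v^2=\sum_{Q\ni v}(u^Q_v-t_v)^2$. Therefore
\[
q\cdot\xi=\sum_{Q}c_Q(u^Q)+5m\sum_{v}\sum_{Q\ni v}(u_v^Q-t_v)^2 .
\]
If one of the squares is nonzero, the right-hand side is at least $-5m+5m=0$. Otherwise $\xi=\xi^x$ for $x=(t_1,\dots,t_k)$, and the right-hand side equals $c(x)\ge0$. This proves (a) and (b).
\end{proof}

\subsection{Linear Formulations}

We apply the Encoding Lemma to the unique disjointness inequalities used in~\cite{FMPTW15,KW15}.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Take $a=2$. Identify $x\in\DD^k$ with the set $\{(v,x_v):v\in[k]\}$. For a set $y\subseteq[k]\times\DD$, let $z_v=1$ if $(v,x_v)\in y$ and $z_v=0$ otherwise. The tables
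\[
c^y_{\{v,v'\}}(x_v,x_{v'})=2z_vz_{v'}-\frac{z_v+z_{v'}}{k-1}+\frac1m
\]
take values in $[-5,5]$ and satisfy $c^y(x)=(1-|y\cap x|)^2\ge0$.

Each of $K$, $K^=$ and $K^\infty$ contains all points $\xi^x$ and satisfies the inequalities of Lemma~\ref{lem:encoding}(a). So by Lemma~\ref{lem:factor}, a linear formulation of size $r$ writes the matrix $(1-|y\cap x|)^2$ as a sum of $r+1$ nonnegative rank-one matrices. The support of each summand is a rectangle that contains no pair with $|y\cap x|=1$. By Lemma~\ref{lem:kw}, it contains at most $2^{kD}$ disjoint pairs. These rectangles cover all $D^k2^{kD-k}$ disjoint pairs, so
\[
r+1\ge(D/2)^k .
\]

Choose $k=d\lceil\log^{1/3}W\rceil$. Then $N=O(k^2)$, and the factor $C_0$ in~\eqref{eq:size} is $2^{O(k^2)}$. Let $D=\lfloor(W/C_0)^{d/k}\rfloor$, which is at least $2$ for large $W$. The capacities are at most $W$, and the number of items is at most $NW^{2d/k}=2^{O(\log^{2/3}W)}$. Finally,
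\[
(D/2)^k\ge4^{-k}(W/C_0)^d=W^d/2^{O(\log^{2/3}W)}. \qedhere
\]
\end{proof}

\subsection{A Parity System on Tuples}

For semidefinite programs we need different inequalities. In this subsection and the next, we fix integers $k,a,s$ with
\begin{equation}\label{eq:params}
k>a\ge4,\qquad 1\le s\le k,\qquad as\ge3k .
\end{equation}
In particular, $m\ge5$.

Let $E$ be the edge set of the complete graph on the vertex set $\cQ$. The \emph{type} of an edge $e=\{Q,Q'\}$ is $\type(e)=Q\cap Q'$, which may be empty. For $U\subseteq\cQ$, let $\partial U$ be the set of edges with exactly one endpoint in $U$. We call such an edge set a \emph{cut}. Note that $\partial U\triangle\partial U'=\partial(U\triangle U')$, and that $\partial U=\partial U'$ only if $U'$ is $U$ or its complement.

Choose signs $\sigma_Q\in\{\pm1\}$ with $\prod_Q\sigma_Q=-1$, and write $\sigma_U=\prod_{Q\in U}\sigma_Q$. An assignment $z\in\{\pm1\}^E$ \emph{violates} $Q$ if $\chi_{\partial\{Q\}}(z)\ne\sigma_Q$. Let $\viol(z)$ be the number of violated vertices. Every edge has two endpoints, so $\prod_Q\chi_{\partial\{Q\}}=1$. Hence
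\[
1\le\viol(z)\le m\qquad\text{for all } z .
\]

\begin{definition}[Light sets]
A set $F\subseteq E$ is \emph{light} if at least $s$ elements of $[k]$ lie outside $\bigcup_{e\in F}\type(e)$. A function on $\{\pm1\}^E$ is \emph{light} if it is a linear combination of characters $\chi_F$ with $F$ light.
\end{definition}

Call a set $U\subseteq\cQ$ \emph{small} if $|U|<m/4$. Distinct small sets have distinct cuts.

\begin{proposition}\label{prop:cut}
If $F$ and $F'$ are light and $F\triangle F'$ is a cut, then $F\triangle F'=\partial U$ for a small set $U$.
\end{proposition}

\begin{proof}
Let $Z,Z'\subseteq[k]$ be sets of size $s$ that are avoided by all types in $F$ and in $F'$, respectively. An edge whose type meets both $Z$ and $Z'$ lies in neither $F$ nor $F'$, so it does not cross the cut.

Let $\cQ^*$ consist of all $Q\in\cQ$ that meet both $Z$ and $Z'$. Take $Q_1,Q_2\in\cQ^*$, and choose $v_i\in Q_i\cap Z$ and $v_i'\in Q_i\cap Z'$. Since $a\ge4$, some $Q\in\cQ$ contains $v_1,v_1',v_2,v_2'$. For each $i$, either $Q=Q_i$, or the type of the edge $\{Q,Q_i\}$ meets both $Z$ and $Z'$. So $Q_1$, $Q$ and $Q_2$ lie on the same side of the cut. It follows that one side contains all of $\cQ^*$. The other side has size at most
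\[
|\cQ\setminus\cQ^*|\le2\binom{k-s}{a}\le2\Bigl(1-\frac sk\Bigr)^am\le2\exp(-3)\,m<\frac m4 . \qedhere
\]
\end{proof}

Given this property, the construction of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08} applies.

\begin{lemma}[The Parity Lemma]\label{lem:parity}
There is a function $\Psi\colon\{\pm1\}^E\to[-2^m,2^m]$ such that
\begin{enumerate}
\item[(a)] $\E[\Psi]=1$ and $\E[\Psi\cdot\viol]=0$, and
\item[(b)] $\E[\Psi f^2]\ge0$ for every light function $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi=\sum_{U\text{ small}}\sigma_U\chi_{\partial U}$. Then $\E[\Psi\chi_F]=\sigma_U$ if $F=\partial U$ for a small set $U$, and $\E[\Psi\chi_F]=0$ otherwise. The empty set and all singletons are small, and $\viol=\sum_Q\frac12(1-\sigma_Q\chi_{\partial\{Q\}})$. This gives (a).

For (b), call two light sets $F,F'$ equivalent if $F\triangle F'$ is a cut. This is an equivalence relation. For equivalent $F,F'$, let $U(F,F')$ be the small set given by Proposition~\ref{prop:cut}. Fix a representative $F_0$ of their class. The set $U(F_0,F)\triangle U(F_0,F')$ has the same cut as $U(F,F')$. It has fewer than $m/2$ elements, so it is not the complement of $U(F,F')$, and the two sets must be equal. Hence
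\[
\E[\Psi\chi_F\chi_{F'}]=\sigma_{U(F,F')}=\sigma_{U(F_0,F)}\,\sigma_{U(F_0,F')} .
\]
For inequivalent light sets, $\E[\Psi\chi_F\chi_{F'}]=0$. So the matrix of these moments is block diagonal, and each block has the form $\mathbf v\mathbf v^{\mathsf T}$. It is therefore positive semidefinite, which is (b).
\end{proof}

\subsection{From Light Squares to Psd Rank}

We now give each edge a table of signs, indexed by the assignments to its type. Let
\[
\cJ=\{(e,u): e\in E,\ u\in\DD^{\type(e)}\}.
\]
For $y\in\{\pm1\}^\cJ$ and $x\in\DD^k$, define $y[x]\in\{\pm1\}^E$ by $y[x]_e=y_{(e,\,x_{\type(e)})}$. For fixed $x$ and uniform $y$, the vector $y[x]$ is uniform and independent of the remaining coordinates of $y$.

\begin{lemma}[The Lifting Lemma]\label{lem:lifting}
The matrix $S(y,x)=\viol(y[x])-\frac12$ has psd rank $\Omega\bigl((D/\log D)^{k-s+1}\bigr)$. The implied constant depends only on $k$, $a$ and $s$.
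\end{lemma}

The proof follows the plan of Lee, Raghavendra and Steurer~\cite{LRS15}: form a test matrix, pass to a low-degree square, and restrict at random. The normalization in the first step is what lets us avoid a loss in the exponent.

\begin{proof}
Let $S(y,x)=\tr(A_yB_x)$ with $A_y,B_x\in\mathbb S_+^r$. We may assume $r\le D^k$. Let $\Psi$ be given by Lemma~\ref{lem:parity}, and put $\Delta=2^m$ and $\gamma=1/(4(m+1))$. Recall that $0<S(y,x)\le m$.

\begin{description}
\item[1. Normalizing the factorization.]
The kernel of $\E_yA_y$ lies in the kernel of every $A_y$. By restricting all factors to the range of $\E_yA_y$, which does not increase $r$, we may assume that this matrix is invertible. For invertible $M$, replacing $(A_y,B_x)$ by $(MA_yM^{\mathsf T},\,M^{-\mathsf T}B_xM^{-1})$ preserves $S$. So we may assume that $\E_yA_y=I$. Then $\tr B_x=\E_yS(y,x)\le m$ for all $x$.

Let $\Sigma=\E_xB_x+I/r$. Then $\Sigma^{-1}\preceq rI$ and $\tr\Sigma\le m+1$. Replace $A_y$ by $r\,\Sigma^{1/2}A_y\Sigma^{1/2}$ and $B_x$ by $r^{-1}\Sigma^{-1/2}B_x\Sigma^{-1/2}$. The new factorization satisfies
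\begin{equation}\label{eq:normal}
\E_xB_x\preceq I/r,\qquad \tr B_x\le m\ \text{ for all }x,\qquad \E_y\ntr A_y\le m+1 .
\end{equation}

\item[2. Finding negative eigenvalues.]
Define the symmetric matrix
\[
T(y)=r\,\E_x\bigl[\Psi(y[x])\,B_x\bigr].
\]
By~\eqref{eq:normal}, its eigenvalues lie in $[-\Delta,\Delta]$. Its entries are polynomials in $y$ of degree at most $|E|$. Let
\[
\phi(y)=\ntr\bigl(T(y)A_y\bigr)=\E_x\bigl[\Psi(y[x])\,S(y,x)\bigr].
\]
Then $|\phi(y)|\le\Delta m$, and $\E_y\phi(y)=-\frac12$ by Lemma~\ref{lem:parity}(a).

Call $y$ \emph{negative} if $T(y)$ has an eigenvalue that is at most $-\gamma$. If $y$ is not negative, then $\phi(y)\ge-\gamma\ntr A_y$. Hence
\[
-\tfrac12=\E_y\phi(y)\ge-\gamma(m+1)-\Delta m\Pr[y\text{ negative}],
\]
so $y$ is negative with probability at least $1/(4\Delta m)$. Let $\mu$ be the distribution of a uniformly chosen eigenvalue of $T(y)$, counted with multiplicity, for uniform $y$. We have shown that
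\[
\mu\bigl([-\Delta,-\gamma]\bigr)\ge\frac1{4\Delta mr}.
\]

\item[3. Passing to a low-degree square.]
For an integer $\ell\ge1$, let $\Omega_\ell=\int(\Delta-t)^{2\ell}\,d\mu(t)$, and let $\mu_\ell$ be the distribution with density $(\Delta-t)^{2\ell}/\Omega_\ell$ with respect to $\mu$. Step~2 gives $\Omega_\ell\ge(\Delta+\gamma)^{2\ell}/(4\Delta mr)$. Therefore
\[
\mu_\ell\bigl((-\gamma/2,\Delta]\bigr)\le4\Delta mr\Bigl(\frac{\Delta+\gamma/2}{\Delta+\gamma}\Bigr)^{2\ell}.
\]
Since $r\le D^k$, we can choose $\ell=O(\log D)$ so that this is at most $\gamma/(8\Delta)$. The mean of $\mu_\ell$ is then at most $-\frac\gamma2\cdot\frac34+\frac\gamma8=-\frac\gamma4$.

Let $G(y)=\Omega_\ell^{-1/2}(\Delta I-T(y))^\ell$. This is a symmetric matrix whose entries have degree at most $\nu:=\ell|E|=O(\log D)$. By construction,
\[
\E_y\ntr\bigl(G(y)^2\bigr)=1\qquad\text{and}\qquad\E_y\ntr\bigl(T(y)G(y)^2\bigr)\le-\gamma/4 .
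\]
Put $X(x,y)=G(y)B_x^{1/2}$. The first relation together with~\eqref{eq:normal}, and the second relation together with the definition of $T$, give
\begin{equation}\label{eq:square}
\E_{x,y}\|X\|_F^2\le1\qquad\text{and}\qquad\E_{x,y}\bigl[\Psi(y[x])\,\|X\|_F^2\bigr]\le-\gamma/4 .
\end{equation}

\item[4. Removing the heavy monomials.]
Expand $G(y)=\sum_{J}\widehat G(J)\chi_J(y)$, where $J$ ranges over the subsets of $\cJ$ of size at most $\nu$. Parseval's identity gives $\sum_J\|\widehat G(J)\|_F^2=r$. Call $J$ \emph{heavy for $x$} if the edge set
\[
J[x]=\{e\in E:(e,x_{\type(e)})\in J\}
\]
is not light. Let
\[
Y(x,y)=\sum_{J\text{ heavy for }x}\widehat G(J)\,\chi_J(y)\,B_x^{1/2}.
\]
Fix $x$ and all coordinates of $y$ that do not occur in $y[x]$. Every entry of $X-Y$ is then a light function of $y[x]$. So Lemma~\ref{lem:parity}(b) implies
\begin{equation}\label{eq:light}
\E_{x,y}\bigl[\Psi(y[x])\,\|X-Y\|_F^2\bigr]\ge0 .
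\end{equation}

Next we bound $Y$. For fixed $J$ and $v\in[k]$, let $V_v=\{u_v:(e,u)\in J,\ v\in\type(e)\}$, a set of size at most $\nu$. If $v$ lies in the type of an edge of $J[x]$, then $x_v\in V_v$. If $J$ is heavy for $x$, this happens for at least $k-s+1$ indices $v$. The coordinates of $x$ are independent, so
\[
\Pr_x[J\text{ is heavy for }x]\le2^k(\nu/D)^{k-s+1}.
\]
Let $\eta^2=\E_{x,y}\|Y\|_F^2$ with $\eta\ge0$. From $B_x\preceq mI$ and Parseval's identity we obtain
\begin{equation}\label{eq:heavy}
\eta^2\le m\sum_J\|\widehat G(J)\|_F^2\,\Pr_x[J\text{ is heavy for }x]\le m\,r\,2^k(\nu/D)^{k-s+1}.
\end{equation}
\end{description}

To finish, note that $\bigl|\|X\|_F^2-\|X-Y\|_F^2\bigr|\le2\|X\|_F\|Y\|_F+\|Y\|_F^2$. By~\eqref{eq:square}, \eqref{eq:light} and the Cauchy--Schwarz inequality, $\gamma/4\le\Delta(2\eta+\eta^2)$. Thus $\eta\ge\gamma/(12\Delta)$, and~\eqref{eq:heavy} gives $r=\Omega\bigl((D/\nu)^{k-s+1}\bigr)$.
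\end{proof}

\subsection{Semidefinite Formulations}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Let $a=\lceil6d/\eps\rceil$, let $k$ be a multiple of $d$ with $k\ge2ad/\eps$, and let $s=\lceil\eps k/(2d)\rceil$. These constants satisfy~\eqref{eq:params}, and $k-s+1>k(1-\eps/(2d))$.

Take the Table Knapsack with parameters $(d,k,a,D)$, where $D=\lfloor(W/C_0)^{d/k}\rfloor$. Then $D^k=\Theta(W^d)$ and $D^2\le D^a=O(W^{\eps/2})$. By~\eqref{eq:size}, the capacities are at most $W$, and there are at most $W^\eps$ items once $W$ is large. The number $\beta$ from Lemma~\ref{lem:encoding} is $O(D^2W)$, so $2\beta\le W^{1+\eps}$ for large $W$.

Fix $y\in\{\pm1\}^\cJ$. The type of every edge incident with $Q$ is a subset of $Q$. So whether $y[x]$ violates $Q$ depends only on $x_Q$, and we can define a table system by
\[
c^y_Q(x_Q)=\begin{cases}1-1/m&\text{if $y[x]$ violates $Q$,}\\-1/m&\text{otherwise.}\end{cases}
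\]
Its value is $c^y(x)=\viol(y[x])-1\ge0$. Let $p^y$ be the profit vector that Lemma~\ref{lem:encoding} assigns to $c^y$.

Let $R$ be $K$, $K^=$, $K^\infty$, or a $(1+W^{-1-\eps})$-relaxation of $K$. In each case $R$ contains all points $\xi^x$, and every $\xi\in R$ satisfies
\[
p^y\cdot\xi\le(1+W^{-1-\eps})\beta\le\beta+\tfrac12 .
\]
So the affine function $f_y(\xi)=\beta+\frac12-p^y\cdot\xi$ is nonnegative on $R$, and $f_y(\xi^x)=\viol(y[x])-\frac12$. If $R$ has a semidefinite formulation of size $r$, then Lemmas~\ref{lem:factor} and~\ref{lem:lifting} give
\[
r+1=\Omega\bigl((D/\log D)^{k-s+1}\bigr)=\Omega\bigl(W^{d-\eps/2}/\log^kW\bigr).
\]
Hence $r\ge W^{d-\eps}$ for large $W$. This proves both parts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apx}]
Apply Theorem~\ref{thm:sdp} with $d=1$, with $\eps/3$ in place of $\eps$, and with $W=\lfloor(1/\delta)^{1/(1+\eps/3)}\rfloor$. The instance has at most $(1/\delta)^\eps$ items. Since $\delta\le W^{-1-\eps/3}$, part~2 applies to every $(1+\delta)$-relaxation. As $(1-\eps/3)/(1+\eps/3)>1-\eps$, the resulting bound $W^{1-\eps/3}$ is at least $(1/\delta)^{1-\eps}$ for small $\delta$.
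\end{proof}

\section{Matching Upper Bounds}\label{sec:upper}

We recall the standard construction~\cite{MRC90,CCZ10}.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Write $w(j)\in\Z_{>0}^d$ for the vector of weights of item $j$. A \emph{load} is an integer vector $\omega$ with $0\le\omega\le b$. There are at most $(W+1)^d$ loads.

For $K$, take a node $(j,\omega)$ for every $0\le j\le n$ and every load $\omega$. From $(j-1,\omega)$ there is an unlabeled arc to $(j,\omega)$. If $\omega+w(j)$ is a load, there is also an arc with label $j$ to $(j,\omega+w(j))$. The source is $(0,0)$, and all nodes $(n,\omega)$ are joined to a sink. For $K^=$, only $(n,b)$ is joined to the sink. For $K^\infty$, the nodes are the loads themselves. The source is $0$, arcs with label $j$ lead from $\omega$ to $\omega+w(j)$, and every node is joined to the sink.

Each network is acyclic and has $O(n(W+1)^d)$ arcs. The unit flows from the source to the sink are exactly the convex combinations of paths. Mapping a flow to the vector whose $j$-th entry is the total flow on arcs with label $j$ gives the required formulation.
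\end{proof}

\section{Open Problems}\label{sec:open}

We have determined the exponent of the capacity for linear and semidefinite formulations. Several questions remain.
\begin{enumerate}
\item Is size $(nW)^{1-o(1)}$ necessary when $n=W^\alpha$ for a constant $0<\alpha\le1$? Our bounds leave a gap of a factor about $n$.
\item Does the bound $W^{1-\eps}$ hold with only $O_\eps(\log W)$ items? This would combine our exponent with the $2^{\Omega(n)}$ bound of~\cite{BI26}.
\item Can the error term $2^{O(\log^{2/3}W)}$ in Theorem~\ref{thm:lp} be reduced to a polylogarithmic factor?
\end{enumerate}

\end{document}
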